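# A subconvex bound for Dedekind zeta functions, uniform in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $K/\mathbb Q$ is Galois of large degree $n$ and absolute discriminant $D$, then $|\zeta_K(\frac12+it)|\le C^n\big(D(1+|t|)^n\big)^{1/4-\delta}$, with absolute constants $C$ and $\delta>0$. The same bound holds for class group $L$-functions. The proof amplifies a cubic moment on $\mathrm{PGL}_2$ over the varying field $K$. One consequence is Siegel's mean value formula for random ideal lattices in Galois fields of growing degree and root discriminant.

## 1. Introduction

Nelson and Venkatesh [NV] evaluated moments of $L$-functions of arbitrarily large degree, over families just small enough to recover the convexity bound. They raised the problem of passing from there to a power saving. Such savings were later found in every rank [N2, N3]. In those results the base field is fixed, and the saving tends to zero as the degree grows.

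This paper obtains a saving that does not depend on the degree. The $L$-functions considered are Dedekind zeta functions, and the base field is allowed to vary. As in [NV], we interpret a moment at the convexity threshold as a period. The role of their small parameter is played by the inverse of the discriminant.

### 1.1. Overview of results

Let $K$ be a number field of degree $n$ and absolute discriminant $D$. Let $\omega$ be a character of its class group, so that $L(s,\omega)=\zeta_K(s)$ when $\omega$ is trivial. The convexity bound reads
$$|L(\tfrac12+it,\omega)|\le C_\varepsilon^{\,n}\big(D(1+|t|)^n\big)^{1/4+\varepsilon}.$$

**Theorem 1.** *There are absolute constants $\delta>0$, $C$ and $n_0$ such that, for every Galois extension $K/\mathbb Q$ of degree $n\ge n_0$, every $\omega$ and every real $t$,*
$$|L(\tfrac12+it,\omega)|\le C^n\big(D(1+|t|)^n\big)^{1/4-\delta}.\tag{1.1}$$
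*Moreover, for each $\varepsilon>0$ and each such $K$ of degree $n\geq n_0(\varepsilon)$,*
$$|L(\tfrac12,\omega)|\le C_\varepsilon^{\,n}D^{17/72+\varepsilon}.\tag{1.2}$$

Nothing is assumed about the structure of the Galois group, the ramification, or Artin's conjecture. The factor $C^n$ is absorbed by the saving once the root discriminant $D^{1/n}$ exceeds an absolute constant.

The main step applies to all number fields. Write $I_K(X)$ for the number of integral ideals of norm at most $X$.

**Theorem 2.** *There is an absolute constant $c$ such that, for all $K,\omega,t$, all $\varepsilon>0$ and all $1\le X\le D$,*
$$|L(\tfrac12+it,\omega)|\le C_\varepsilon^{\,n}(2+|t|)^{cn}D^{1/4+\varepsilon}\left(\frac{X+X^7D^{-1/2}}{I_K(X)^2}\right)^{1/6}.$$

This saves a power of $D$ whenever $I_K(X)\ge X^{1/2+\eta}$ for some $X\in[D^\eta,D^{1/12}]$, with $\eta>0$ fixed. We cannot verify such a condition for every field, which is the reason for the hypotheses of Theorem 1. We do not treat ramified characters.

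An estimate of the shape (1.1) is the main hypothesis in work of Gargava and Viazovska [GV] on ideal lattices. They verify it for cyclotomic fields. Combining their theorem with ours gives the following.

**Corollary.** *There is an absolute $\eta>0$ with the following property. Let $K$ run through a sequence of Galois number fields with $n\to\infty$ and $D^{1/n}\to\infty$. Let $\Lambda\subset K\otimes\mathbb R$ be a Haar-random ideal lattice of covolume one, and let $B$ be the centered ball of volume $V$ for the form $\operatorname{tr}(x\bar x)$. Then*
$$\mathbb E\,\#(\Lambda\cap B)=1+V+O\big(V^{1/2}D^{-\eta}\big).$$

### 1.2. Strategy

We describe the argument informally, for $t=0$.

The group $\mathrm{PGL}_2$ over $K$ has about $D^{3/2}$ everywhere spherical cuspidal representations $\sigma$ with bounded archimedean parameters. The convexity bound for $L(\frac12,\sigma)^3$ is also $D^{3/2}$. These cubes are nonnegative, and the Eisenstein series contribute $|L(\frac12,\omega)|^6$ to their sum. A sharp bound for the cubic moment therefore gives exactly convexity.

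We insert an amplifier of length $X$, which multiplies the term of interest by $I_K(X)^2$. The amplified moment is the integral of the square of an Eisenstein series over Hecke translates of the diagonal torus. These translates are indexed by fractions whose denominators have norm at most $X^2$.

Estimating each denominator separately would cost a factor $X^3$. We treat all denominators in one large sieve inequality, which costs only $X$. The necessary orthogonality fails for a few badly shaped ideal lattices. We show that these have small measure, and control them by an arithmetic form of Clifford's inequality.

Finally, the amplifier must have enough terms. A large Galois group contains a large abelian subgroup. A Linnik-type theorem over the fixed field of that subgroup supplies many primes whose norms are a small power of $D$.

### 1.3. Comparison with other work

(i) Subconvexity in the discriminant is known for abelian fields [Bu, PY], for cubic fields [DFI, BHM], and for such extensions of a fixed field [MV]. The published results that we know of all use a factor of $\zeta_K$ having degree at most two over a fixed or much smaller field. We use no such factor. For the role of these bounds in the distribution of torus orbits, see [ELMV].

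(ii) The use of a nonnegative cubic moment is due to Conrey and Iwaniec [CI]. The identity of §5 is a version of Motohashi's formula [Mo]. Its derivation from a period follows the plan of [MV, §4.5], carried out over a fixed field in [N1]; see also [Wu]. Amplification is the method of Duke, Friedlander and Iwaniec. Our contribution is to bound the amplified formula uniformly in the field.

(iii) Lemma 1(iii) is close to a theorem of Groenewegen [Gr]. The complex displacement of §6 is in the spirit of Bernstein and Reznikov [BR]. The argument of §8 is of van der Corput type, and for fixed $K$ Heath-Brown [HB] has a better exponent. The primes used in §9 come from Weiss [We] and Thorner and Zaman [TZ].

### 1.4. General notation and conventions

**Adeles.** Let $\mathbb A$ be the adele ring of $K$, let $|y|$ be the idelic norm, and set $\mathcal C=K^\times\backslash\mathbb A^\times$. For $v\mid\infty$, put $d_v=[K_v:\mathbb R]$ and write $\|x\|$ for the usual absolute value, so that $|x|_v=\|x\|^{d_v}$. Multiplying an adele by a real scalar affects only its archimedean components.

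Let $\psi$ be the standard character of $\mathbb A/K$, with $\psi_v(x)=e^{2\pi i\operatorname{tr}x}$ at infinity. Give $\mathbb A$ its self-dual measure. Fix a finite idele $\mathfrak d$ generating the different. Then $|\mathfrak d|=1/D$, and the Fourier transform of $1_{\widehat{\mathcal O}}$ is $x\mapsto D^{-1/2}1_{\widehat{\mathcal O}}(\mathfrak dx)$.

The measure $d^\times y$ gives volume one to each $\mathcal O_v^\times$. At each infinite place it pushes forward under $|\cdot|_v$ to $2\,dr/r$. Integrals in $y$ are over $\mathcal C$ unless stated otherwise, and we usually omit the measure. Let $R$ be the volume of the norm one subgroup of $\mathcal C$.

**Characters.** A quasi-character $\chi$ of $\mathcal C$ is *unramified* if it is trivial on the maximal compact subgroup of $\mathbb A^\times$. We write $\xi(s,\chi)$, $\xi(s,\sigma)$ and $\xi(s)$ for Euler products over all places, using $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$. No power of $D$ is included. Thus
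$$\xi(s,\chi)=\chi(\mathfrak d)D^{1/2-s}\xi(1-s,\chi^{-1}),\qquad R=D^{1/2}\operatorname*{Res}_{s=1}\xi(s).\tag{1.3}$$

**Asymptotic notation.** Fix a small $\varepsilon>0$. The letter $C$ denotes a constant depending at most on $\varepsilon$. We write $Y\lesssim Z$ for $|Y|\le C^nD^{O(\varepsilon)}Z$. The notation $Y\lesssim_TZ$ allows a further factor $T^{O(n)}$. The constants in both exponents are absolute.

At most $n$ prime ideals lie over each rational prime. With $\tau$ the divisor function, it follows that
$$\tau(\mathfrak a)\le C^n\mathrm N\mathfrak a^{\varepsilon},\qquad \zeta_K(1+\varepsilon)\le C^n,\qquad I_K(X)\le C^nX^{1+\varepsilon}.$$
Rademacher's convexity bound [Ra] states that, for $-\varepsilon\le\Re s\le1+\varepsilon$,
$$|L(s,\omega)|\le C^n\Big|\frac{1+s}{1-s}\Big|\big(D(3+|\Im s|)^n\big)^{(1+\varepsilon-\Re s)/2}.\tag{1.4}$$
In particular, $R\lesssim D^{1/2}$.

# Part I. Ideal lattices

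## 2. Counting points in boxes

Let $\mathcal B=\{x\in\mathbb A:|x_v|_v\le1\text{ for all }v\}$. Put
$$h(y)=\#\{\alpha\in K:\alpha y\in\mathcal B\},\qquad \Omega(x)=1_{\widehat{\mathcal O}}(x_f)\prod_{v\mid\infty}(1+\|x_v\|)^{-4}.$$
Factoring over places gives
$$\int_{\mathbb A^\times}\Omega(y)|y|^{1+\varepsilon}\le C^n.\tag{2.1}$$

**Lemma 1.** *Let $y\in\mathbb A^\times$.*

1. *We have $\sum_{\alpha\in K}\Omega(\alpha y)\le C^nh(y)$. In particular, $h(y/4)\le C^nh(y)$.*
2. *We have $h(y)=1$ if $|y|>1$, and $h(y)\le C^n$ if $|y|=1$.*
3. *We have $h(y)\lesssim1+|y|^{-1/2}+D^{-1/2}|y|^{-1}$.*
4. *The integral of $h(yt)-1$ over the norm one classes $t$ is at most $C^n|y|^{-1-\varepsilon}$.*

*Proof.* (i) Cover each archimedean $K_v$ by balls of radius $1/2$ centered on a fixed lattice. A product of such balls, times $\widehat{\mathcal O}$, contains at most $h(y)$ of the points $\alpha y$, because their differences lie in $\mathcal B$. The suprema of $\Omega$ on these products sum to at most $C^n$. For the second claim, note that $\Omega\ge C^{-n}$ on $4\mathcal B$.

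(ii) The first claim is the product formula. The second follows from it and (i).

(iii) Apply Poisson summation to the product of $1_{\widehat{\mathcal O}}$ with the self-dual Gaussian. This function lies between $C^{-n}1_{\mathcal B}$ and $C^n\Omega$, so
$$h(y)\le C^nD^{-1/2}|y|^{-1}h(\mathfrak d/y).\tag{2.2}$$
With (ii), this settles the ranges $|y|\ge1$ and $|y|\le1/D$. It also gives $h(\mathfrak d)\le C^nD^{1/2}$.

Suppose that $1/D\le|y|\le1$, and put $y'=\mathfrak d/y$. If $h(y)=1$ or $h(y')=1$, the claim is clear from (2.2). We may therefore assume that both are at least $2$. Unfolding gives
$$\int_{t\in\mathcal C}\big(h(yt/2)-1\big)\big(h(y'/2t)-1\big)=\sum_{\mu\in K^\times}\operatorname{vol}\{t\in\mathbb A^\times:t\in\mathcal B,\ \mu\mathfrak d/4t\in\mathcal B\}.$$
A summand vanishes unless $x=\mu\mathfrak d/4$ lies in $\mathcal B$. In that case it equals
$$\tau(\mu\mathfrak d)\prod_{v\mid\infty}2\log(1/|x_v|_v)\le C^n|x|^{-\varepsilon}\lesssim1.$$
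The integral is thus $\lesssim h(\mathfrak d/4)\lesssim D^{1/2}$.

Let $U$ be the set of ideles that are units at the finite places and satisfy $\frac12\le\|t_v\|\le2$ at infinity. On $U$ the integrand is at least $h(y)h(y')/4$. The volume of $U$ is at least $1$, and the fibers of $U\to\mathcal C$ have at most $h(1/4)\le C^n$ elements. Hence $h(y)h(y')\lesssim D^{1/2}$. Multiplying (2.2) by $h(y)$ now gives $h(y)^2\lesssim|y|^{-1}$.

(iv) Shrinking $y$ by a real scalar can only increase $h(y)$. The integral is therefore at most
$$\frac1{\log2}\int_{|y|/2\le|x|\le|y|}(h(x)-1)\ll|y|^{-1-\varepsilon}\int_{\mathbb A^\times}1_{\mathcal B}(x)|x|^{1+\varepsilon}.$$
We conclude by (2.1). ∎

## 3. A large sieve inequality

### 3.1. Setting

For an integral ideal $\mathfrak c$, let $\mathcal F(\mathfrak c)$ be the set of elements of $\mathbb A_f/\widehat{\mathcal O}$ with annihilator $\mathfrak c$. Let $W$ be a measurable function on $\mathbb A^\times$ satisfying
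$$|W(x)|\le|x|^{1/2-\varepsilon}\,\Omega(x)^2.\tag{3.1}$$
For $y\in\mathcal C$ and $b\in\mathbb A_f/\widehat{\mathcal O}$, define
$$S(y,b)=\sum_{\alpha\in K^\times}W(\alpha\mathfrak dy)\psi(\alpha yb).$$

Let $1\le Q\le2D^2$. Inserting the factor $(DQ|\mathfrak dy|)^{3\varepsilon}\ge1$ and using (2.1), we obtain
$$\int_{|y|\ge1/Q}\sum_{\alpha\in K^\times}\frac{|W(\alpha\mathfrak dy)|^2}{\Omega(\alpha\mathfrak dy)}\lesssim1.\tag{3.2}$$
Terms outside the support of $\Omega$ are omitted.

By Möbius inversion, the Ramanujan sum $\sum_{b\in\mathcal F(\mathfrak c)}\psi(\alpha yb)$ is bounded by $\sum\mathrm N\mathfrak g$, taken over the ideals $\mathfrak g$ dividing both $\mathfrak c$ and $\alpha\mathfrak dy$. The condition $\mathfrak g\mid\alpha\mathfrak dy$ saves a factor $\mathrm N\mathfrak g^{1+\varepsilon}$ in (2.1). For $\mathrm N\mathfrak c\le Q$, this gives
$$\int_{\mathcal C}|y|^{1/2+2\varepsilon}\Big|\sum_{b\in\mathcal F(\mathfrak c)}S(y,b)\Big|\lesssim D^{1/2}.\tag{3.3}$$

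### 3.2. Main result

**Proposition 1.** *Let $\mathcal F$ be the union of the sets $\mathcal F(\mathfrak c)$ with $\mathrm N\mathfrak c\le Q$. Then*
$$\int_{|y|\ge1/Q}\sum_{b\in\mathcal F}|S(y,b)|^2\lesssim D^{1/2}Q+Q^4.$$

*Proof.* At each infinite place, convolve $(1+\|x\|)^{-4}$ with a fixed nonzero nonnegative Schwartz function whose Fourier transform is supported in the unit ball. Multiplying the results by $1_{\widehat{\mathcal O}}$, we obtain a function $\Phi$ on $\mathbb A$ such that
$$C^{-n}\Omega\le\Phi\le C^n\Omega,\qquad \widehat\Phi(0)\le C^nD^{-1/2},\qquad \operatorname{supp}\widehat\Phi\subset\mathfrak d^{-1}\mathcal B.$$

Given $y$ with $|y|\ge1/Q$, let $y'$ be its multiple by the real scalar in $(0,1]$ for which $|y'|=1/Q$. Then $\Phi(\alpha\mathfrak dy')\ge C^{-n}\Omega(\alpha\mathfrak dy)$. Poisson summation gives
$$\sum_{\alpha\in K}\Phi(\alpha\mathfrak dy')\psi(\alpha y(b-b'))=DQ\sum_{\beta\in K}\widehat\Phi\Big(\frac{\beta/y'+b-b'}{\mathfrak d}\Big).\tag{3.4}$$
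Call $b\in\mathcal F$ *exceptional* for $y$ if $\beta/y'+b-b'\in\mathcal B$ for some $b'\in\mathcal F$ and some $\beta\ne0$.

*The other fractions.* If $b$ and $b'$ are not exceptional, then (3.4) equals $DQ\,\widehat\Phi(0)1_{b=b'}$. The corresponding vectors $\alpha\mapsto\Phi(\alpha\mathfrak dy')^{1/2}\psi(\alpha yb)$ are thus orthogonal in $\ell^2(K)$. By Bessel's inequality,
$$\sum_{b\text{ not exceptional}}|S(y,b)|^2\le C^nD^{1/2}Q\sum_{\alpha\in K^\times}\frac{|W(\alpha\mathfrak dy)|^2}{\Omega(\alpha\mathfrak dy)}.$$
By (3.2), the integral of this is $\lesssim D^{1/2}Q$.

*The number of exceptional fractions.* Fix the annihilators $\mathfrak c,\mathfrak c'$ of $b,b'$, and let $f$ be a finite idele generating $[\mathfrak c,\mathfrak c']$. There are at most $h(f/y')-1$ choices of $\beta$. Each determines $b-b'$, and leaves at most $\mathrm N(\mathfrak c,\mathfrak c')$ choices of the pair $(b,b')$. Since $|f/y'|=Q/\mathrm N[\mathfrak c,\mathfrak c']$, Lemma 1(iv) gives, for every $Y\ge1/Q$,
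$$\int_{Y\le|y|\le2Y}\#\{b\text{ exceptional for }y\}\lesssim\sum_{\mathfrak c,\mathfrak c'}\frac{\mathrm N(\mathfrak c,\mathfrak c')\,\mathrm N[\mathfrak c,\mathfrak c']}{Q}\lesssim Q^3.$$

*Their size.* If $1/Q\le|y|\le D$, then Lemma 1(i) and (iii) give
$$|S(y,b)|\lesssim|\mathfrak dy|^{1/2}h(\mathfrak dy)\lesssim1+|y|^{-1/2}\ll Q^{1/2}.$$
If $|y|\ge D$, we use $\Omega(x)\le|x|^{-1}$ and Lemma 1(i) and (ii) to get $|S(y,b)|^2\le C^nD/|y|$. Summing dyadically over $Y$, we find that the exceptional fractions contribute $\lesssim Q^4$. ∎

# Part II. The cubic moment

## 4. Automorphic preliminaries

### 4.1. Spherical forms

Let $G=\mathrm{PGL}_2$, and put
$$\mathbf a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad \mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \mathbf w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Our functions on $G(\mathbb A)$ are right invariant under the standard maximal compact subgroup. We describe them in the Iwasawa coordinates $\mathbf n(x)\mathbf a(y)k$, and use the measure $dx\,|y|^{-1}d^\times y\,dk$, where $dk$ has mass one. We write $F^c$ for the constant term of $F$, and put $F^\circ=F-F^c$.

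Let $\sigma$ be an everywhere spherical cuspidal representation, or let $\sigma=\chi\boxplus\chi^{-1}$ with $\chi$ unramified. In the second case we write $\chi$ for $\sigma$ in subscripts. Denote its Hecke eigenvalues by $\lambda_\sigma(\mathfrak a)$ and its archimedean parameters by $\pm\nu_v$. Its Whittaker function is
$$W_\sigma(y)=|y|^{1/2}\lambda_\sigma(y_f)\prod_{v\mid\infty}2d_vK_{d_v\nu_v}(2\pi d_v\|y_v\|),$$
where $\lambda_\sigma(y_f)=0$ unless $y_f$ is integral. With our measures, the classical local integrals carry no extra constants. For $\Re s$ large,
$$\int_{\mathbb A^\times}W_\sigma|y|^{s-1/2}=\xi(s,\sigma),\qquad \int_{\mathbb A^\times}W_\sigma W_{\sigma'}\chi(y)|y|^{s-1}=\frac{\xi(s,\sigma\times\sigma'\times\chi)}{\xi(2s,\chi^2)}.\tag{4.1}$$

For cuspidal $\sigma$, put $\varphi_\sigma=\sum_{\alpha\in K^\times}W_\sigma(\alpha\mathfrak dy)\psi(\alpha x)$. This function is real-valued.

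Let $E_\chi$ be $\chi(\mathfrak d)^{-1}\xi(1,\chi^2)$ times the Eisenstein series formed from $\chi(y)|y|^{1/2}$. Then
$$E_\chi^\circ=\sum_{\alpha\in K^\times}W_\chi(\alpha\mathfrak dy)\psi(\alpha x),\qquad E^c_\chi=|y|^{1/2}\sum_\pm\chi^{\pm1}(y/\mathfrak d)\,\xi(1,\chi^{\pm2}).\tag{4.2}$$

Modulo one-dimensional representations, a square-integrable $F$ has the expansion (see [GJ])
$$F=\sum_\sigma\frac{\langle F,\varphi_\sigma\rangle}{\|\varphi_\sigma\|^2}\varphi_\sigma+\frac12\int\frac{\langle F,E_\chi\rangle}{|\xi(1,\chi^2)|^2}E_\chi\,d\chi.\tag{4.3}$$
Here $\chi$ runs over the unramified unitary characters, and $d\chi=dt/(2\pi R)$ on each line $\chi_0|\cdot|^{it}$.

We need one deep fact: **$\xi(\frac12,\sigma)\ge0$ for every cuspidal representation of $\mathrm{PGL}_2$ over a number field** (see [Gu] and [LR, Theorem 1]).

### 4.2. The square of an Eisenstein series

Let $E=E_1$ and $\rho=E^2$. Cauchy's formula and (1.4) show that
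$$E^c=|y|^{1/2}(c_0+c_1\log|y|),\qquad c_0,c_1\lesssim1.$$
We may therefore write $(E^c)^2=\oint c(s)|y|^s\,ds$. The contour is the circle $|s-1|=\varepsilon$, and $c(s)$ is a polynomial in $(s-1)^{-1}$ which is $\lesssim1$ there. Also
$$\rho^c=(E^c)^2+r,\qquad r=\sum_{\alpha\in K^\times}W_1(\alpha\mathfrak dy)^2.$$

Put $\mathsf E_s=E_{|\cdot|^{s-1/2}}/(D^{s-1/2}\xi(2s))$. Its constant term is
$$|y|^s+M(s)|y|^{1-s},\qquad M(s)=D^{-1/2}\xi(2s-1)/\xi(2s).$$
Define
$$\rho^\natural=\rho-\oint c(s)\mathsf E_s\,ds.$$
The constant term of $\rho^\natural$ is $r$ plus a polynomial in $\log|y|$. Hence $\rho^\natural$ and all its derivatives are square-integrable.

**Lemma 2.** *For $\sigma$ cuspidal and $\chi$ unitary,*
$$\langle\rho^\natural,\varphi_\sigma\rangle=D^{-1/2}\xi(\tfrac12,\sigma)^2,\qquad \langle\rho^\natural,E_\chi\rangle=D^{-1/2}|\xi(\tfrac12,\chi)|^4.$$

*Proof.* The series $\mathsf E_s$ are orthogonal to cusp forms. Unfolding and (4.1) give
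$$\int E_{|\cdot|^w}E\,\varphi_\sigma=D^{2w-1/2}\xi(\tfrac12+w,\sigma)^2.$$
Setting $w=0$ gives the first formula.

For the second, we use Zagier's form of the Rankin–Selberg method ([Za]; adelically, [MV, §§4.3–4.4]). For a function of logarithmic growth, it computes the pairing with a unitary Eisenstein series as the continued Mellin transform of the rapidly decaying part of the constant term. Here that part is $r$. By (4.1), the pairing is
$$\chi(\mathfrak d)\xi(1,\chi^{-2})\int r(y)\chi^{-1}(y)|y|^{s-1}\Big|_{s=1/2}=D^{-1/2}\chi(\mathfrak d)^2\xi(\tfrac12,\chi^{-1})^4.$$
Now apply (1.3). ∎

### 4.3. The amplifier

Let $T_{\mathfrak l}$ be the Hecke operator with eigenvalues $\lambda_\sigma(\mathfrak l)$. With ideals represented by finite ideles,
$$T_{\mathfrak l}F(g)=\mathrm N\mathfrak l^{-1/2}\sum_{\mathfrak a\mathfrak b=\mathfrak l}\ \sum_{b\in\mathfrak a^{-1}\widehat{\mathcal O}/\widehat{\mathcal O}}F\big(g\,\mathbf a(\mathfrak a/\mathfrak b)\mathbf n(b)\big).\tag{4.4}$$

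Let $1\le X\le D$, and choose complex numbers $|x_{\mathfrak l}|\le1$ for $\mathrm N\mathfrak l\le X$. Put
$$A(\sigma)=\sum x_{\mathfrak l}\lambda_\sigma(\mathfrak l),\qquad \mathcal A=\Big(\sum x_{\mathfrak l}T_{\mathfrak l}\Big)\Big(\sum\bar x_{\mathfrak l}T_{\mathfrak l}\Big).$$
On the unitary spectrum, $\mathcal A$ acts by $|A(\sigma)|^2$. The Hecke relations give
$$\mathcal A=\sum_{\mathrm N\mathfrak l\le X^2}\alpha_{\mathfrak l}T_{\mathfrak l},\qquad |\alpha_{\mathfrak l}|\le\tau(\mathfrak l)\,I_K\big(X/\mathrm N\mathfrak l^{1/2}\big)\lesssim X/\mathrm N\mathfrak l^{1/2}.\tag{4.5}$$
Write $\mathcal A(s)$ for the eigenvalue of $\mathcal A$ on $|y|^s$ and on $\mathsf E_s$. Then $\mathcal A(s)\lesssim X^3$ for $-\varepsilon\le\Re s\le1+\varepsilon$.

The amplified cubic moment is encoded by the following **nonnegative** measure $m$ on the spectrum. Its cuspidal atoms and its continuous part are, respectively,
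$$\frac{\xi(\frac12,\sigma)^3|A(\sigma)|^2}{\|\varphi_\sigma\|^2},\qquad\qquad \frac{|\xi(\frac12,\chi)|^6|A(\chi)|^2}{2|\xi(1,\chi^2)|^2}\,d\chi.$$

## 5. Two expansions of a period

### 5.1. The period

The gamma factors in $m$ decay exponentially. To remove this decay we displace the diagonal torus by a distance $u$, which will later be made imaginary. A reader interested only in bounded $t$ may take $u=0$.

For small real $u$, let $g_u\in G(\mathbb A)$ be trivial at the finite places and equal to
$$\begin{pmatrix}\cosh(u/2)&\sinh(u/2)\\\sinh(u/2)&\cosh(u/2)\end{pmatrix}$$
at each infinite place. Its Iwasawa coordinates are $x=\tanh u$ and $y=1/\cosh u$. Conjugation by either $\mathbf w$ or $\mathbf a(-1)$ carries $g_u$ to $g_{-u}$. Put $z=-\sinh^2u$, and define
$$P(F)=2\int_{|y|\ge1}F^\circ(\mathbf a(y)g_u),\qquad \Pi(f)=2\int_{|y|\le1}f(\mathbf a(y)g_u).$$
We have $\Pi(|y|^s)=2R(\cosh u)^{-ns}/s$, and we take this as the definition when $\Re s\le0$. The functional $\Pi$ kills the quasi-characters that are nontrivial on the norm one classes.

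Set
$$H_\sigma(z)=\prod_{v\mid\infty}{}_2F_1\Big(\tfrac{d_v}2(\tfrac12+\nu_v),\tfrac{d_v}2(\tfrac12-\nu_v);\tfrac{d_v}2;z\Big).$$
On the support of $m$, each $\nu_v$ lies in $i\mathbb R\cup(-\frac12,\frac12)$. There, $H_\sigma$ has **nonnegative Taylor coefficients**.

**Lemma 3.** *We have $P(\varphi_\sigma)=\xi(\frac12,\sigma)H_\sigma(z)$. Also, as an identity of meromorphic functions of $\chi$,*
$$P(E_\chi)=\xi(\tfrac12,\chi)\xi(\tfrac12,\chi^{-1})H_\chi(z)+\Pi(E_\chi^c).$$

*Proof.* Consider Hecke's integral $\int F^\circ(\mathbf a(y)g_u)|y|^s$ for $\Re s$ large. Fold the range $|y|\le1$ onto $|y|\ge1$ using $\mathbf w$. This continues the integral to $s=0$, where its value is $P(F)-\Pi(F^c)$. Indeed, a term $|y|^a$ of $F^c$ contributes
$$R(\cosh u)^{-na}\Big(\frac1{s-a}-\frac1{s+a}\Big).$$

The same integral unfolds to an Euler product. At $s=0$ its archimedean factors are $\int W_v(y)\psi_v(y\sinh u)\,d^\times y$, with $W_v$ the local factor of $W_\sigma$. Expanding $\psi_v$ in a power series and applying the local form of (4.1) gives the local $L$-factor times the stated hypergeometric series. ∎

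### 5.2. The spectral expansion

The functional $P$ and its derivatives in $u$ are continuous for suitable $L^2$-Sobolev norms, since such norms control the rapid decay of $F^\circ$ on Siegel sets. We use this only qualitatively, for a given $K$. It allows us to apply $P$ term by term to the expansion (4.3) of $\mathcal A\rho^\natural$, and to differentiate the result in $u$.

One-dimensional representations are killed by $P$. Lemmas 2 and 3 therefore give
$$P(\mathcal A\rho^\natural)=D^{-1/2}\int H_\sigma(z)\,dm(\sigma)+\mathcal R_1,\tag{5.1}$$
where $\mathcal R_1$ collects the terms $\Pi(E_\chi^c)$. Only the characters $\chi=|\cdot|^w$ contribute to it. By (4.2) and the symmetry $w\mapsto-w$,
$$\mathcal R_1=2\int_{\Re w=0}\frac{\xi(\frac12+w)^2\xi(\frac12-w)^2}{D^{1/2+w}\,\xi(1+2w)}\,\mathcal A(\tfrac12+w)\,\frac{(\cosh u)^{-n(1/2-w)}}{\frac12-w}\,\frac{dw}{2\pi i}.$$

### 5.3. The geometric expansion

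Applying Lemma 3 to $\mathsf E_s$ and using (1.3), we find
$$P(\mathcal A\rho^\natural)=P(\mathcal A\rho)-\Pi\big(\mathcal A(E^c)^2\big)-\mathcal R_2,\tag{5.2}$$
where
$$\mathcal R_2=\oint c(s)\mathcal A(s)\Big(\frac{\xi(s)^2}{\xi(2s)}H_{|\cdot|^{s-1/2}}(z)+M(s)\Pi(|y|^{1-s})\Big)ds.$$

We now remove the growth of $\rho$ at both ends of the torus. Put
$$\rho_1(g)=\rho(g)-E^c(g)^2-E^c(\mathbf wg)^2.$$
This function is left invariant under $\mathbf w$ and under $\mathbf a(K^\times)$. On any right translate of the diagonal torus it is $O(\min(|y|,|y|^{-1})^{1-\varepsilon})$, and hence integrable. Folding by $\mathbf w$ gives
$$P(\mathcal A\rho)-\Pi\big(\mathcal A(E^c)^2\big)=\mathcal G-\mathcal R_3,\tag{5.3}$$
where
$$\mathcal G=\int_{\mathcal C}\mathcal A\rho_1(\mathbf a(y)g_u),\qquad \mathcal R_3=2\int_{|y|\ge1}\mathcal Ar(\mathbf a(y)g_u).$$
By (4.4) and a change of variable in $y$,
$$\mathcal G=\sum_{\mathfrak l}\frac{\alpha_{\mathfrak l}}{\mathrm N\mathfrak l^{1/2}}\sum_{\mathfrak c\mid\mathfrak l}\tau(\mathfrak l/\mathfrak c)J(\mathfrak c),\qquad J(\mathfrak c)=\sum_{b\in\mathcal F(\mathfrak c)}\int_{\mathcal C}\rho_1(\mathbf a(y)\mathbf n(b)g_u).\tag{5.4}$$

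Each translate can be folded at its own midpoint. Represent $b\in\mathcal F(\mathfrak c)$ by an adele supported at the places dividing $\mathfrak c$. At those places $|b_v|_v>1$, so
$$\mathbf w\,\mathbf n(b_v)\in\mathbf a(b_v^{-2})\mathbf n(-b_v)G(\mathcal O_v).$$
Let $\tilde b$ be the idele equal to $b$ at these places and to $1$ elsewhere, so that $|\tilde b|=\mathrm N\mathfrak c$. The integrand in (5.4) is then invariant under $y\mapsto-1/(y\tilde b^2)$. Consequently
$$J(\mathfrak c)=2\sum_{b\in\mathcal F(\mathfrak c)}\int_{|y|\ge1/\mathrm N\mathfrak c}\Big(E^\circ(g)^2+2E^c(g)E^\circ(g)-E^c(\mathbf wg)^2\Big),\tag{5.5}$$
where $g=\mathbf a(y)\mathbf n(b)g_u$. The Iwasawa heights of $g$ and $\mathbf wg$ are $(\cosh u)^{-n}$ times $|y|$ and $1/(|y|\,\mathrm N\mathfrak c^2)$, respectively.

Combining (5.1), (5.2) and (5.3), we obtain
$$D^{-1/2}\int H_\sigma(z)\,dm(\sigma)=\mathcal G-\mathcal R_1-\mathcal R_2-\mathcal R_3.\tag{5.6}$$

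## 6. The amplified moment

### 6.1. Imaginary displacement

Put
$$W(x)=W_1(x/\cosh u)\,\psi_\infty(x\tanh u),$$
and form $S(y,b)$ from $W$ as in §3. Then
$$E^\circ(\mathbf a(y)\mathbf n(b)g_u)=S(y,b),\qquad r(\mathbf a(y)g_u)=\sum_{\alpha\in K^\times}W(\alpha\mathfrak dy)W(-\alpha\mathfrak dy).$$

The Bessel formula of §4.1 extends $W$ holomorphically in $u$ to a neighborhood of the segment $i(-\frac\pi2,\frac\pi2)$ on which $\Re(1/\cosh u)>|\Im\tanh u|$. There $W$ decays exponentially in $x_\infty$, locally uniformly in $u$. By (5.5), the terms $\mathcal G$ and $\mathcal R_3$ continue along this segment. So do $\mathcal R_1$ and $\mathcal R_2$, by their explicit formulas.

The right side of (5.6) is even in $u$. It is therefore a holomorphic function of $z$ near the interval $[0,1)$. Its Taylor coefficients at $z=0$ may be computed by differentiating the left side, so they are nonnegative. By Pringsheim's theorem, its Taylor series has radius of convergence at least $1$. By Tonelli's theorem, **(5.6) holds for all $z\in[0,1)$**.

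Let $T\ge2$. From now on we take $u=i\theta$ with $\cos\theta=1/T$ and $\theta>0$, so that $z=1-T^{-2}$. We have
$$K_0(x)\le Cx^{-\varepsilon}e^{-x},\qquad \frac{1-\sin\theta}{\cos\theta}\ge\frac1{2T}.$$
Together with the divisor bound, these give
$$|W(x)|\le C^nT^{n/2}|x|^{1/2-\varepsilon}1_{\widehat{\mathcal O}}(x_f)\prod_{v\mid\infty}e^{-\pi\|x_v\|/T}\lesssim_T|x|^{1/2-\varepsilon}\Omega(x)^2.$$
The estimates of §3 thus apply to $W$, with $\lesssim_T$ in place of $\lesssim$.

### 6.2. The remainder terms

**Lemma 4.** *We have $\mathcal R_1,\mathcal R_2,\mathcal R_3\lesssim_TX^3$.*

*Proof.* In $\mathcal R_1$, move the contour to $\Re w=\frac12-\varepsilon$. No pole is crossed, since $\xi(1+2w)\ne0$ for $\Re w\ge0$. By (1.3), the first fraction in the integrand equals
$$D^{w-1/2}\,\xi(\tfrac12+w)^4/\xi(1+2w).$$
By (1.4) and Stirling's formula, this is $\lesssim e^{-n|\Im w|}$ on the new contour. The bound follows from $\mathcal A(s)\lesssim X^3$.

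In $\mathcal R_2$, both $\xi(s)^2/\xi(2s)$ and $RM(s)$ are $\lesssim1$ on the contour. Each hypergeometric factor has bounded Taylor coefficients there, so it is $O(T^2)$.

In $\mathcal R_3$, expand $\mathcal A$ by (4.4) and (4.5). The function $r$ is left invariant under $\mathbf n(\mathbb A)$. Each resulting integral is therefore $\lesssim_T1$, by (3.2) with $Q=X^2$. The coefficients have total size at most
$$\sum_{\mathfrak l}|\alpha_{\mathfrak l}|\,\tau(\mathfrak l)\,\mathrm N\mathfrak l^{1/2}\lesssim X^3.\qquad∎$$

### 6.3. The translates of the torus

**Lemma 5.** *We have $\mathcal G\lesssim_TD^{1/2}X+X^7$.*

*Proof.* By (4.5) and (5.4),
$$\mathcal G\lesssim\sum_{\mathrm N\mathfrak c\le X^2}\frac{X}{\mathrm N\mathfrak c}|J(\mathfrak c)|.$$
Restrict to a dyadic range $Q/2<\mathrm N\mathfrak c\le Q$, and consider the three terms of (5.5).

- By Proposition 1, the first contributes $\lesssim_TD^{1/2}Q+Q^4$ to $\sum_{\mathfrak c}|J(\mathfrak c)|$.
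- In the second, $E^c(g)$ is independent of $b$ and is $\lesssim_T|y|^{1/2+2\varepsilon}$. By (3.3), this term contributes $\lesssim_TD^{1/2}$ for each $\mathfrak c$.
- The third has integral $\lesssim_TR/\mathrm N\mathfrak c$ for each $b$. It too contributes $\lesssim_TD^{1/2}$ for each $\mathfrak c$.

There are $\lesssim Q$ ideals in the range. Its contribution to $\mathcal G$ is therefore $\lesssim_TX(D^{1/2}+Q^3)$. We conclude by summing over $Q\le2X^2$. ∎

### 6.4. Main result

**Proposition 2.** *For every class group character $\omega$ and every $T\ge2$,*
$$\int_{-T}^{T}\frac{|L(\frac12+it,\omega)|^6}{|L(1+2it,\omega^2)|^2}\,\big|A(\omega|\cdot|^{it})\big|^2\,dt\lesssim_TD^{3/2}X+DX^7.$$

*Proof.* By (5.6) and Lemmas 4 and 5,
$$\int H_\sigma(1-T^{-2})\,dm(\sigma)\lesssim_TDX+D^{1/2}X^7.$$
By positivity, we may discard everything except the characters $\omega|\cdot|^{it}$ with $|t|\le T$. On these, $d\chi=dt/(2\pi R)$, and $R\lesssim D^{1/2}$. It remains to bound each archimedean weight from below by a fixed negative power of $T$.

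Put $a=\frac{d_v}2(\frac12+it)$. Keep only the term of index $k=\lceil T^2\rceil$ in the hypergeometric series. Since $|\Im a|^2\le k$ and $z^k\gg1$, this term is $\gg k^{-1}|\Gamma(a)|^{-2}$. The gamma factors in $m$ have size $|\Gamma(a)|^6/|\Gamma(2a)|^2$. By Stirling's formula, the product is
$$\gg\frac{|\Gamma(a)|^4}{k\,|\Gamma(2a)|^2}\gg T^{-3}.\qquad∎$$

# Part III. Application to Dedekind zeta functions

## 7. The discriminant aspect

We prove Theorem 2. It is convenient to work slightly to the right of the critical line, where the Eisenstein Hecke eigenvalues cannot be small.

Fix $t_0\in\mathbb R$, and put $w_0=\varepsilon+it_0$ and $T=2+|t_0|$. Let $\lambda$ denote the Hecke eigenvalues attached to $\omega|\cdot|^{w_0}$. For a prime ideal $\mathfrak p$, set $q=\mathrm N\mathfrak p^\varepsilon$. For $k\ge1$,
$$|\lambda(\mathfrak p^k)|\ge\frac{q^{k+1}-q^{-k-1}}{q+q^{-1}}\ge q-q^{-1}.$$
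The right side is always at least $2^\varepsilon-2^{-\varepsilon}$. It is at least $1$ for all but $2^{1/\varepsilon}n$ primes. Thus $|\lambda(\mathfrak l)|\ge C^{-n}$ for every $\mathfrak l$. Choosing $x_{\mathfrak l}=\overline{\lambda(\mathfrak l)}/|\lambda(\mathfrak l)|$, we obtain
$$A(\omega|\cdot|^{w_0})\ge C^{-n}I_K(X).\tag{7.1}$$

Put $Z=D^{3/2}X+DX^7$, and consider the holomorphic function
$$f(w)=w\,e^{n(w-it_0)^2}L(\tfrac12+w,\omega)^3A(\omega|\cdot|^w),\qquad 0\le\Re w\le\tfrac14.$$
By (1.4), we have $|t\,L(1+2it,\omega^2)|\lesssim(2+|t|)^{O(n)}$. Apply Proposition 2 on the intervals $j\le|t-t_0|\le j+1$. Since
$$\sum_{j\geq0}(T+j)^{O(n)}e^{-2nj^2}\le C^nT^{O(n)},$$
we find that $\int_{\Re w=0}|f|^2\lesssim_TZ$.

On the line $\Re w=\frac14$, the same integral is $\lesssim_TD^{O(1)}$, by (1.4). The $L^2$-norms of $f$ on vertical lines are logarithmically convex. The bound $\lesssim_TZ$ therefore persists for $0\le\Re w\le2\varepsilon$.

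Averaging over the disc of radius $\varepsilon$ about $w_0$ gives $|f(w_0)|^2\lesssim_TZ$. By (7.1),
$$|L(\tfrac12+\varepsilon+it_0,\omega)|\lesssim_T\big(Z/I_K(X)^2\big)^{1/6}.$$
This holds for all $t_0$ and all $\omega$. The functional equation gives the same bound on $\Re s=\frac12-\varepsilon$. The Phragmén–Lindelöf principle then gives it on $\Re s=\frac12$. This proves Theorem 2. ∎

## 8. The $t$-aspect

To obtain (1.1), we also need a saving in $t$ that loses nothing in $D$.

**Proposition 3.** *For every number field $K$, every $\omega$ and every real $t$,*
$$L(\tfrac12+it,\omega)\lesssim D^{1/4}(1+|t|)^{(3/16+O(\varepsilon))n}.$$

We evaluate Tate's integral on a Gaussian whose phase agrees with that of $|x|^{-it}$ to second order.

*Proof.* By conjugation and (1.4), we may assume that $t$ exceeds a large absolute constant. In this proof, $\lesssim$ also absorbs $t^{O(\varepsilon n)}$, and $c$ denotes a positive absolute constant.

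*The test function.* Put $x_0=(t/2\pi)^{1/2}$, $B=t^{1/8}$ and $V=B^n$. Let $\Phi=1_{\widehat{\mathcal O}}\prod_{v\mid\infty}\Phi_v$, where
$$\Phi_v(x_0+x)=B^{-d_v/2}e^{-\|x\|^2/B^2}\psi_v(x^2/2-x_0x).$$
The cubic error in the phase of $\Phi_v(x)|x|_v^{it}$ has size $tB^3/x_0^3\ll t^{-1/8}$. Hence
$$\Big|\int\Phi_v(x)|x|_v^{1/2+it}\,d^\times x\Big|\gg(B/x_0)^{d_v/2}\gg t^{-3d_v/16}.$$
It suffices to show that the Tate integral $\mathcal Z$ of $\Phi$ against $\omega|\cdot|^{1/2+it}$ is $\lesssim D^{1/4}$.

*The tails.* Put $Y_\pm=V^{\pm1}D^{-1/2}$ and $\Theta(y)=|y|^{1/2}\sum_{\alpha\in K}\Phi(\alpha y)$. Applying Poisson summation in the range $|y|<Y_-$, we obtain
$$\begin{aligned}|\mathcal Z|\ll{}&\int_{Y_-\le|y|\le Y_+}|\Theta(y)|+R|\Phi(0)|Y_+^{1/2}+R|\widehat\Phi(0)|Y_-^{-1/2}\\&+Y_+^{-1/2-\varepsilon}\int_{\mathbb A^\times}|\Phi(y)||y|^{1+\varepsilon}+Y_-^{1/2+\varepsilon}\int_{\mathbb A^\times}|\widehat\Phi(y)||y|^{1+\varepsilon}.\end{aligned}$$
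Both $|\Phi_v|$ and $|\widehat\Phi_v|$ are Gaussians of width $\asymp B$ and height $\asymp B^{-d_v/2}$, centered at distance $O(x_0)$ from the origin. Each of the last four terms is therefore $\lesssim D^{1/4}$. The first integral is over a set of measure $\lesssim D^{1/2}$. By Cauchy–Schwarz, it remains to prove that
$$\int_{Y_-\le|y|\le Y_+}|\Theta(y)|^2\lesssim1.\tag{8.1}$$

*The middle range.* Expand the square, let $\alpha$ be the difference of the two summation variables, and apply Poisson summation to the other one. This gives
$$|\Theta(y)|^2=\sum_{\alpha,\beta\in K}\mathcal W(\alpha y,\beta/y),\qquad \mathcal W(a,b)=\int_{\mathbb A}\Phi(x+a)\overline{\Phi(x)}\psi(bx)\,dx.$$
Evaluating the Gaussian integrals, we find
$$|\mathcal W(a,b)|\le C^nD^{-1/2}1_{\widehat{\mathcal O}}(a_f)1_{\widehat{\mathcal O}}(\mathfrak db_f)\prod_{v\mid\infty}e^{-c\|a_v\|^2/B^2-cB^2\|a_v+b_v\|^2}.$$

The term $\alpha=\beta=0$ contributes $\lesssim RD^{-1/2}\lesssim1$ to (8.1). For the terms in which exactly one variable vanishes, insert $(Y_+/|y|)^{1+\varepsilon}$ or $(|y|/Y_-)^{1+\varepsilon}$ and unfold. Those with $\alpha=0$ contribute $\lesssim D^{1/2}Y_+/V=1$. Those with $\beta=0$ contribute $\lesssim D^{-1/2}/(Y_-V)=1$.

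For the remaining terms, set $\mu=\alpha\beta$ and unfold. They contribute at most
$$C^nD^{-1/2}\sum_{\substack{\mu\in K^\times\\\mu\mathfrak d\text{ integral}}}\tau(\mu\mathfrak d)\prod_{v\mid\infty}\int_{K_v^\times}e^{-c\|a\|^2/B^2-cB^2\|a+\mu/a\|^2}d^\times a.\tag{8.2}$$

We claim that each local integral is $\ll B^{-d_v}|\mu|_v^{-1/2}e^{-c'\|\mu\|/B^2}$ for some absolute $c'>0$. Since
$$\|\mu\|/B^2\ll\|a\|^2/B^2+B^2\|a+\mu/a\|^2,$$
we may extract the last factor and keep $e^{-cB^2\|a+\mu/a\|^2/2}$. This is invariant under $a\mapsto\mu/a$, so we may restrict to $\|a\|^2\ge\|\mu\|$. The claim then follows from $\|a+\mu/a\|\ge\min_\pm\|a\pm\sqrt{-\mu}\|$.

Use the divisor bound, and sort the $\mu$ into boxes $\|\mu\|_v\le r_v$. With $r=(r_v)$ regarded as an archimedean idele, (8.2) is
$$\lesssim\frac{D^{-1/2}}V\int_{r_v>0}\big(h(\mathfrak d/r)-1\big)|r|^{-1/2+\varepsilon}\prod_{v\mid\infty}e^{-c'r_v/2B^2}\frac{dr_v}{r_v}.$$
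By Lemma 1(ii) and (iii), we have $h(\mathfrak d/r)-1\lesssim D^{1/2}(|r|^{1/2}+|r|)$. The integral is thus $\lesssim D^{1/2}V$, which proves (8.1). ∎

## 9. Galois fields

### 9.1. Ideals of small norm

We use the following consequence of [TZ, Theorem 3.1], which makes explicit a theorem of Weiss [We].

> There is an absolute constant $c$ with the following property. Let $K/F$ be an abelian extension of degree $k$. Put $m=[F:\mathbb Q]$, let $D_F$ be the absolute discriminant of $F$, and let $\mathcal Q$ be the largest norm of the conductor of a character of $\mathrm{Gal}(K/F)$. Set $Y=2D_F\mathcal Qm^m$. Then, for $x\ge Y^c$, at least $Y^{-c}x/(k\log x)$ primes of $F$ of norm at most $x$ split completely in $K$.

**Lemma 6.** *Let $K/\mathbb Q$ be Galois of degree $n\ge n_0(\varepsilon)$. Then $D^{1/12}\lesssim I_K(D^{1/12})$.*

*Proof.* Let $k$ be the largest order of an abelian subgroup of $\mathrm{Gal}(K/\mathbb Q)$. A group of order $p^e$ has an abelian subgroup of order $p^j$ with $j(j+1)/2\ge e$. Applying this classical fact to the Sylow subgroups gives
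$$\log n\le\sum_{p\le k}\frac{(\log k)^2}{\log p}\ll k.$$

Let $F$ be the fixed field of an abelian subgroup of order $k$. The conductor–discriminant formula reads $D=D_F^k\prod_\chi\mathrm N\mathfrak f_\chi$, with $\chi$ running over the characters of $\mathrm{Gal}(K/F)$. If $\chi_0$ has the largest conductor, then $\mathcal Q\le\mathrm N\mathfrak f_\chi\,\mathrm N\mathfrak f_{\chi_0\bar\chi}$ for every $\chi$. Multiplying over $\chi$ gives $(D_F\mathcal Q)^k\le D^2$.

Also $m^m\le n^{n/k}\le e^{O(n)}$. For $n\ge n_0(\varepsilon)$, we conclude that $Y^c\le C^nD^\varepsilon$.

If $D^{1/12}\ge Y^c$, the quoted theorem gives the claim. Otherwise $D\le C^n$, and the claim is trivial. ∎

### 9.2. Proof of the main theorem

Take $X=D^{1/12}$ in Theorem 2 and apply Lemma 6. Writing $\mathcal T=(1+|t|)^n$, we obtain
$$L(\tfrac12+it,\omega)\lesssim D^{1/4-1/72}\,\mathcal T^{c},\tag{9.1}$$
with $c\ge1$ absolute. At $t=0$ this is (1.2).

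Now take the geometric mean of (9.1) and Proposition 3, with weights $\kappa=1/(32c)$ and $1-\kappa$. The result is
$$|L(\tfrac12+it,\omega)|\le C^nD^{1/4-\kappa/72+O(\varepsilon)}\,\mathcal T^{7/32+O(\varepsilon)}.$$
Choosing $\varepsilon$ to be a sufficiently small absolute constant gives (1.1), with $\delta=\kappa/144$. ∎

### 9.3. Proof of the corollary

Gargava and Viazovska [GV, Theorem 7] prove the stated formula, for every $\eta<\eta_0$, in any family of fields of signature $(r_1,r_2)$ satisfying the following conditions. The positive constants $\eta_0,\eta_1,\eta_2$ and $C$ must be independent of the field.

- We have $|\zeta_K(\frac12+it)|\le C^nD^{1/4-\eta_0}(1+|t|)^{r_1(1/2-\eta_1)+2r_2(1/4-\eta_2)}$, and $r_1\eta_1+2r_2\eta_2>2$.
- We have $n/\log D\to0$.
- We have $\log\operatorname{Res}_{s=1}\zeta_K(s)=o(\log D)$.

For large $n$, the first condition follows from Theorem 1 with $\eta_0=\eta_1=\eta_2=\delta$. The second is our assumption on the root discriminant. The third is the Brauer–Siegel theorem for Galois fields. ∎

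## References

[BHM] V. Blomer, G. Harcos and P. Michel, *Bounds for modular L-functions in the level aspect*, Ann. Sci. École Norm. Sup. 40 (2007).

[BR] J. Bernstein and A. Reznikov, *Analytic continuation of representations and estimates of automorphic forms*, Ann. of Math. 150 (1999).

[Bu] D. A. Burgess, *On character sums and L-series. II*, Proc. London Math. Soc. 13 (1963).

[CI] J. B. Conrey and H. Iwaniec, *The cubic moment of central values of automorphic L-functions*, Ann. of Math. 151 (2000).

[DFI] W. Duke, J. Friedlander and H. Iwaniec, *The subconvexity problem for Artin L-functions*, Invent. Math. 149 (2002).

[ELMV] M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, *Distribution of periodic torus orbits and Duke's theorem for cubic fields*, Ann. of Math. 173 (2011).

[GJ] S. Gelbart and H. Jacquet, *Forms of GL(2) from the analytic point of view*, Proc. Sympos. Pure Math. 33, Part 1 (1979).

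[Gr] R. P. Groenewegen, *An arithmetic analogue of Clifford's theorem*, J. Théor. Nombres Bordeaux 13 (2001).

[Gu] J. Guo, *On the positivity of the central critical values of automorphic L-functions for GL(2)*, Duke Math. J. 83 (1996).

[GV] N. Gargava and M. Viazovska, *Mean value for random ideal lattices*, arXiv:2411.14973.

[HB] D. R. Heath-Brown, *The growth rate of the Dedekind zeta-function on the critical line*, Acta Arith. 49 (1988).

[LR] E. Lapid and S. Rallis, *On the nonnegativity of $L(\frac12,\pi)$ for $\mathrm{SO}_{2n+1}$*, Ann. of Math. 157 (2003).

[Mo] Y. Motohashi, *An explicit formula for the fourth power mean of the Riemann zeta-function*, Acta Math. 170 (1993).

[MV] P. Michel and A. Venkatesh, *The subconvexity problem for $\mathrm{GL}_2$*, Publ. Math. IHÉS 111 (2010).

[N1] P. D. Nelson, *Eisenstein series and the cubic moment for PGL(2)*, arXiv:1911.06310.

[N2] P. D. Nelson, *Spectral aspect subconvex bounds for $\mathrm U_{n+1}\times\mathrm U_n$*, Invent. Math. 232 (2023).

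[N3] P. D. Nelson, *Bounds for standard L-functions*, arXiv:2109.15230.

[NV] P. D. Nelson and A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021).

[PY] I. Petrow and M. P. Young, *The fourth moment of Dirichlet L-functions along a coset and the Weyl bound*, Duke Math. J. 172 (2023).

[Ra] H. Rademacher, *On the Phragmén–Lindelöf theorem and some applications*, Math. Z. 72 (1959).

[TZ] J. Thorner and A. Zaman, *An explicit bound for the least prime ideal in the Chebotarev density theorem*, Algebra Number Theory 11 (2017).

[We] A. Weiss, *The least prime ideal*, J. Reine Angew. Math. 338 (1983).

[Wu] H. Wu, *On Motohashi's formula*, arXiv:2001.09733.

[Za] D. Zagier, *The Rankin–Selberg method for automorphic functions which are not of rapid decay*, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).
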